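\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}\def\G{\mathbb{G}}
\def\cl{\operatorname{cl}}\def\td{\operatorname{td}}\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\title{Quasiminimality of the complex field with a Bessel quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if $\nu$ is not a half-integer, then the complex field with the meromorphic function $J_{\nu+1}/J_\nu$ is quasiminimal and satisfies the analogue of exponential-algebraic closedness. For half-integral $\nu$ the structure is the complex exponential field, whose quasiminimality is Zilber's conjecture; that case is not settled here.
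\end{abstract}

\noindent Mathematics subject classification: 03C48, 03C64, 33C10\\
Key words: quasiminimality, existential closedness, Bessel functions

\tableofcontents

\section{Introduction}

Quasiminimal pregeometry structures \cite{BHHKK} take the place of strongly minimal sets in non-elementary model theory. T.~Hyttinen and K.~Kangas singled out the Zariski-like ones in \cite{HK}. Kangas proved in \cite{Ka} that such a structure, if it is not locally modular, interprets an algebraically closed field or a non-classical group. One stated aim of that work is to reach structures of analytic origin, such as covers and Zilber's pseudo-exponentiation \cite{Z}. Any application of this kind needs a proof that the structure is quasiminimal in the first place. The central problem is Zilber's conjecture that every subset of $\C$ definable in $(\C,+,\cdot,\exp)$ is countable or co-countable.

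M.~Bays and J.~Kirby \cite{BK} reduced the conjecture to exponential-algebraic closedness, which says that every system of exponential equations that is not overdetermined has a solution. Special cases of this are proved in \cite{BM,Ga,MM}. Quasiminimality is known for blurred exponentiation \cite{K2} and for complex powers \cite{GK}, which are multivalued. It is also known for some entire functions constructed for the purpose (see \cite{K3} and the introduction of \cite{De}). It fails for some entire functions \cite{De}.

In the present work, we place the exponential field in a classical one-parameter family, and prove both conjectures for all members of the family other than the exponential field itself. Let $J_\nu$ be the Bessel function of order $\nu\in\C$. The quotient $J_{\nu+1}/J_\nu$ is meromorphic on $\C$. Let $\C_\nu$ be the complex field expanded by its graph. We have $J_{1/2}/J_{-1/2}=\tan$, and for $\nu\in\frac12+\Z$ the structure $\C_\nu$ is interdefinable with $(\C,+,\cdot,\exp)$. Our main theorem (Theorem \ref{main}) is the following.

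\medskip
\emph{If $\nu\notin\frac12+\Z$, then every subset of $\C$ definable with parameters in $\C_\nu$ is countable or co-countable. In a suitable countable language, $\C_\nu$ is a quasiminimal pregeometry structure.}
\medskip

Thus, for example, the real numbers are not definable from $J_1/J_0$. The theorem rests on an existence theorem (Theorem \ref{ec}): every free and rotund system of equations in the Bessel quotient has a Zariski dense set of solutions. There is no restriction on the number of variables, on the coefficients, or on how the function is iterated.

The proof of the existence theorem has three parts. First, we find a divisor at infinity along which some of the equations oscillate rapidly, while the others can be solved by induction. Next, a volume estimate near this divisor gives many approximate solutions. Finally, a counting argument shows that few of these are degenerate, so that Newton's method applies to the others. The counting argument is false for the exponential function (Remark \ref{tan}). We also do not treat the function $J_\nu$ itself, only the quotient.

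In Section 2, we describe the setting. In Section 3, we prove a transcendence inequality by the methods of J.~Ax \cite{Ax} and of \cite{BCFN}. In Section 4, we count approximate solutions, following J.~Pila and A.~Wilkie \cite{PW}. The closest earlier work here is \cite{BKKP}, where an Ax--Schanuel theorem for Bessel functions and logarithms is applied to counting Bessel zeros, and P.~Habegger's work \cite{Ha} on rational points near definable sets. In Section 5, we prove the existence theorem. In Section 6, we deduce the main theorem by the strategy of \cite{BK}.

\section{The setting}

We recall the definition from \cite{BHHKK}. Here tp means quantifier-free type.

\begin{definition}\label{qm}
A structure in a countable language, with a pregeometry $\cl$, is a \emph{quasiminimal pregeometry structure} if:
\begin{itemize}
\item[(QM1)] whether $a\in\cl(b)$ depends only on $\mathrm{tp}(a,b)$;
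\item[(QM2)] the dimension is infinite;
\item[(QM3)] finite sets have countable closure;
\item[(QM4)] if $H,H'$ are countable closed sets of the same type, $a\notin H$ and $a'\notin H'$, then $\mathrm{tp}(H,a)=\mathrm{tp}(H',a')$;
\item[(QM5)] if $H,H'$ are countable closed sets or empty, $b,b'$ are finite tuples with $\mathrm{tp}(H,b)=\mathrm{tp}(H',b')$, and $a\in\cl(H,b)$, then $\mathrm{tp}(H,b,a)=\mathrm{tp}(H',b',a')$ for some $a'$.
\end{itemize}
\end{definition}

\subsection{The Bessel quotient}

Fix $\nu\notin\frac12+\Z$. It is convenient to use the variable $z=-x^2/4$. Put
$$f(z)=\sum_{k\ge0}\frac{z^k}{k!\,\Gamma(k+\nu+1)},\qquad g(z)=\frac{zf'(z)}{f(z)}.$$
Then $J_\nu(x)=(x/2)^\nu f(z)$ and $g(z)=-xJ_{\nu+1}(x)/2J_\nu(x)$. So we may regard $\C_\nu$ as the complex field with the graph of $g$. The functions for consecutive orders satisfy $g_\nu\cdot(g_{\nu+1}+\nu+1)=z$, so we may assume $|\Re\nu|\le\frac12$. Then $zf'$ and $f$ have no common zero. The function $g:\C\to\P^1$ solves the Riccati equation
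\begin{equation}\label{ric}
z\frac{dw}{dz}=R(z,w),\qquad R(z,w)=z-\nu w-w^2.
\end{equation}
The solutions of (\ref{ric}) are the functions $zu'/u-\nu/2$, where $u\neq0$ solves Bessel's equation in $x$. The columns $(u,zu')$ are the solutions of
\begin{equation}\label{lin}
z\frac{dY}{dz}=A(z)Y,\qquad A(z)=\begin{pmatrix}0&1\\ z+\nu^2/4&0\end{pmatrix}.
\end{equation}
Since $\nu\notin\frac12+\Z$, the differential Galois group of (\ref{lin}) is $SL_2$ (\cite{Ko}, Appendix). In particular, (\ref{ric}) has no algebraic solution.

\begin{remark}\label{hankel}
Let $z$ be large, and choose $x$ with $\Re x\ge0$. Upper signs will refer to the quadrant $\Im x\ge0$ and lower signs to the other one. Let $(H,\tilde H)$ be the Hankel functions $(H^{(1)}_\nu,H^{(2)}_\nu)$ in the upper case and $(H^{(2)}_\nu,H^{(1)}_\nu)$ in the lower. Let $g_1$ and $g_2$ be the solutions of (\ref{ric}) given by $\tilde H$ and $H$, and let $q=H/\tilde H$. Then
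$$g=\frac{g_1+qg_2}{1+q},\qquad z\frac{dq}{dz}=(g_2-g_1)q.$$
By Hankel's expansions (\cite{Wa}, Chapter VII), the functions $g_1/x$, $g_2/x$ and $qe^{\mp2ix}$ have asymptotic expansions in powers of $1/x$ in $|\arg x|\le3\pi/4$, and $(g_2-g_1)/x\to\pm i$. In particular, $q$ is bounded within distance $1$ of its quadrant. It also follows that on all of $\C$,
\begin{equation}\label{psi}
\psi(z):=\log(|zf'(z)|^2+|f(z)|^2)=2|\Im x|+O(\log(2+|x|)).
\end{equation}
\end{remark}

\subsection{Systems}

Let $\G=\C\times\P^1$, with the chordal distance on $\P^1$. Let $V\subseteq\G^n$ be an irreducible closed subvariety, with coordinate functions $z_j,w_j$. We allow $w_j=\infty$ and treat $\infty$ as a constant. For $I\subseteq[n]=\{1,\dots,n\}$, let $V_I$ be the closure of the projection of $V$ to $\G^I$.

\begin{definition}
We say that $V$ is \emph{free} if the functions $z_j$ are non-constant and pairwise distinct, and \emph{rotund} if $\dim V_I\ge|I|$ for all $I$. A \emph{system} is a free and rotund $V\subseteq\G^n$ of dimension $n$. It is \emph{simple} if $\dim V_I>|I|$ whenever $\emptyset\ne I\ne[n]$. A \emph{solution} is a point of $V$ at which $w_j=g(z_j)$ for all $j$.
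\end{definition}

We write
$$\theta(z,w)=z\,dw-R(z,w)\,dz,\qquad\theta(z,\infty)=dz,\qquad\theta_j=\theta(z_j,w_j).$$
When such a form is evaluated near a point with $w=\infty$, we divide it by $w^2$ and use the coordinate $1/w$.

A \emph{polynomial} on $\G^n$ is a polynomial in the $z_j$ and in homogeneous coordinates $(a_j,b_j)$ of the $w_j$, homogeneous in each pair. Its absolute value at a point is computed with unit vectors $(a_j,b_j)$.

\section{The transcendence inequality}

We first show that Bessel's equation has no algebraic self-correspondences.

\begin{lemma}\label{rigid}
Let $z_1,z_2$ be non-constant meromorphic functions on a compact Riemann surface. Suppose that a matrix $\Phi$ of meromorphic functions has determinant $1$ and satisfies
\begin{equation}\label{gauge}
d\Phi=A(z_2)\Phi\,\frac{dz_2}{z_2}-\Phi A(z_1)\,\frac{dz_1}{z_1}.
\end{equation}
Then $z_1=z_2$.
\end{lemma}

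\begin{proof}
The matrix $\Phi$ carries solutions of the pull-back of (\ref{lin}) by $z_1$ to solutions of the pull-back by $z_2$. So the two systems have the same exponential factors $\exp(\pm2z_i^{1/2})$ at every point, up to bounded terms in the exponent. Hence $z_1$ and $z_2$ have the same poles, and near each pole $z_1^{1/2}-z_2^{1/2}$ is bounded for a suitable choice of roots. In particular, $z_1/z_2=1$ at the poles, and the two functions have the same degree $d$.

At any other point, let $e_i\ge0$ be the order of vanishing of $z_i$. The local monodromies have eigenvalues $\exp(\pm\pi i\nu e_i)$. If $\nu\notin\Q$, this gives $e_1=e_2$ everywhere. Then $z_1/z_2$ is constant, and so equals $1$.

Suppose now $\nu\in\Q$, so that $\mu=|\nu|<\frac12$. Let $Y_1$ be a fundamental matrix of the first system with determinant $1$. Let $U_1$ and $U_2$ be the first rows of $Y_1$ and $\Phi Y_1$. Then $\Phi_{12}=\det(U_1,U_2)$. At a point which is not a pole, $|U_i|$ has the order of magnitude of $|z_i|^{-\mu/2}$, up to a logarithm. Along a curve tending to a pole on which $z_1$ is real and negative, both $|U_i|$ have the order of magnitude of $|z_1|^{-1/4}$. So $\Phi_{12}$ has order at least $-\mu(e_1+e_2)/2$ at points of the first kind, and at least half the pole order of $z_1$ at the poles. These bounds add up to $d/2-\mu d>0$. Hence $\Phi_{12}=0$.

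So $U_2=\lambda U_1$ with $\lambda$ meromorphic. The same estimates show that $\lambda$ has order $0$ at the poles and $\mu(e_1-e_2)/2$ elsewhere. Thus $\lambda^2=c\,(z_1/z_2)^\mu$. Since $\det(U_i,dU_i)=dz_i/z_i$, we get
$$dz_2/z_2=c\,(z_1/z_2)^\mu\,dz_1/z_1.$$
Near a pole, with the principal branch of the power, $c=1$. If $\mu=0$, we are done. Otherwise $z_2^\mu-z_1^\mu$ is a constant $b$, and $z_2^{1/2}-z_1^{1/2}\sim(b/2\mu)z_1^{1/2-\mu}$. This is bounded, so $b=0$.
\end{proof}

\begin{lemma}\label{ax}
Let $F\supseteq\Q(\nu)$ be an algebraically closed field with a derivation $\partial$, whose field of constants $k$ contains $\nu$. Let $z_1,\dots,z_m\in F\setminus k$ be distinct, $m\ge1$. For each $j$, let $w_{j1},w_{j2},w_{j3}\in F$ be distinct solutions of $z_j\partial w=R(z_j,w)\partial z_j$. Let $y_1,\dots,y_l$ be $\Q$-linearly independent modulo $k$, and let $\partial E_i=E_i\partial y_i$ with $E_i\ne0$.

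Then the $3m+l$ forms $\theta(z_j,w_{ja})$ and $dE_i/E_i-dy_i$ are linearly independent in $\Omega_{F/k}$, and
$$\td\big(k(z_j,w_{ja},y_i,E_i)/k\big)\ge3m+l+1.$$
If only one solution $w_j$ is given for each $j$, the forms $\theta(z_j,w_j)$ are still independent.
\end{lemma}

\begin{proof}
The forms vanish on $\partial$ and $dz_1$ does not, so the inequality follows from the independence. The last statement follows by adjoining more solutions in a Picard--Vessiot extension.

Fix three pairwise non-proportional vectors $p_a\in k^2$. Choose $M_j\in SL_2(F)$ so that $M_jp_a$ has slope $w_{ja}+\nu/2$, and put
$$\omega_j=M_j^{-1}\big(dM_j-A(z_j)M_j\,dz_j/z_j\big).$$
If $p\in k^2$ and $M_jp=(u,v)$, then
\begin{equation}\label{comp}
\det(p,\omega_jp)=u\,dv-v\,du-\big((z_j+\nu^2/4)u^2-v^2\big)\,dz_j/z_j.
\end{equation}
For $u\neq0$ this equals $u^2\theta(z_j,v/u-\nu/2)/z_j$. So the components of $\omega_j$ span the same space as the three forms $\theta(z_j,w_{ja})$. Let $\omega$ be the form with values in $\mathfrak g=\mathfrak{sl}_2(k)^m\oplus k^l$ made up of the $\omega_j$ and the $dE_i/E_i-dy_i$. We must show that its components are independent.

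We have $\omega(\partial)=0$ and $d\omega+\frac12[\omega,\omega]=0$. So the Lie derivative along $\partial$ kills the components of $\omega$. Applying it to a shortest linear relation, we see that components which are independent over $k$ are independent over $F$. Let $\mathfrak h$ be the least $k$-subspace of $\mathfrak g$ with $\omega\in\mathfrak h\otimes\Omega_{F/k}$. The components of $\omega$ in a basis of $\mathfrak h$ are then independent, and the structure equation shows that $\mathfrak h$ is a subalgebra. It remains to prove $\mathfrak h=\mathfrak g$.

Suppose that $\mathfrak h$ does not map onto the $j$-th factor $\mathfrak{sl}_2$. Then its image fixes a line $kp$, and (\ref{comp}) vanishes. Since $dz_j\ne0$, we have $u\ne0$, and $v/u-\nu/2$ is a solution of (\ref{ric}) algebraic over $k(z_j)$. This is impossible.

Suppose that $\mathfrak h$ does not map onto the product of two factors, say the first two. By Goursat's lemma, its image is the graph of an inner automorphism. After multiplying $M_2$ by a constant matrix, we have $\omega_1=\omega_2$. Then $\Phi=M_2M_1^{-1}$ satisfies (\ref{gauge}), so its entries are algebraic over $k(z_1,z_2)$. If $z_1,z_2$ are algebraically independent, we fix $z_1$ and get an algebraic fundamental matrix of (\ref{lin}), which is impossible. Otherwise $z_1,z_2,\Phi$ are functions on a curve. We embed a finitely generated field of definition into $\C$ over $\Q(\nu)$, and Lemma \ref{rigid} gives $z_1=z_2$, a contradiction.

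Since $\mathfrak{sl}_2$ is simple, $\mathfrak h$ now maps onto $\mathfrak{sl}_2^m$, and so contains $[\mathfrak h,\mathfrak h]=\mathfrak{sl}_2^m$. If $\mathfrak h\ne\mathfrak g$, the forms $dE_i/E_i-dy_i$ are dependent over $k$. By Ax's residue lemma (\cite{Ax}, Lemma 4), a non-trivial monomial in the $E_i$ is then constant. This contradicts the assumption on the $y_i$.
\end{proof}

\begin{corollary}\label{trans}
Let $V$ be a system with function field $L$.
\begin{enumerate}
\item The forms $\theta_1,\dots,\theta_n$ are a basis of $\Omega_{L/\C}$.
\item If $V$ is simple and $I\ne[n]$, then no $dz_j$ is in the span of $\{\theta_i:i\in I\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Work in the algebraic closure of $L$. For $I\subseteq[n]$, let $\Theta$ be the span of the $\theta_i$, $i\in I$. Let $k$ be the field of all $h$ with $dh\in\Theta$, and let $I_0=\{i\in I:z_i\in k\}$. For $i\in I_0$ we have $w_i\in k\cup\{\infty\}$. Choose a derivation that kills $\Theta$ but none of the $z_i$, $i\in I\setminus I_0$. By Lemma \ref{ax}, the corresponding $\theta_i$ are independent modulo $dk$. Hence
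$$|I|\ge\dim\Theta\ge\td(k/\C)+|I\setminus I_0|\ge\dim V_{I_0}+|I\setminus I_0|\ge|I|.$$
So equality holds throughout, and (1) follows. In case (2), $\dim V_{I_0}=|I_0|$ forces $I_0=\emptyset$, and then $k=\C$.
\end{proof}

\section{Approximate solutions}

In this section and the next, \emph{definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. The parameter $\rho$ is large, and implied constants do not depend on it.

We use the parametrization theorem (\cite{PW}, Section 5). For a definable family of subsets of $[-1,1]^k$ and an integer $b$, each member is the union of the images of boundedly many $C^b$ maps. These maps are defined on open unit cubes of dimension at most that of the member, their derivatives up to order $b$ are bounded by $1$, and they belong to definable families.

\begin{lemma}\label{det}
For $e\ge1$ and $\varepsilon>0$, there are $d$ and $C_1$ with the following property. Let $B\subseteq[-\rho,\rho]^e$ have dimension less than $e$ and belong to a fixed definable family. Then the integer points within distance $\rho^{-C_1}$ of $B$ lie on $O(\rho^\varepsilon)$ hypersurfaces of degree at most $d$. The numbers $d$ and $C_1$ do not depend on the family.
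\end{lemma}

\begin{proof}
For $e=1$, the set $B$ is finite of bounded size. Let $e\ge2$, and let $M$ be the number of monomials of degree at most $d$ in $e$ variables. Parametrize $B/\rho$, and cut the domains into $O(\rho^\varepsilon)$ cubes of side $\rho^{-\varepsilon/(e-1)}$. Take $M$ points in the image of one cube, and form the determinant of the values of the monomials. By Taylor expansion in $e-1$ variables, as in Section 6 of \cite{PW}, this determinant is $O(\rho^{dM-c\varepsilon M^{e/(e-1)}})$, where $c>0$ depends only on $e$. Since $M\ge d^e/e!$, it tends to $0$ if $d$ is large. Moving the points by $\rho^{-C_1}$, with $C_1=dM+1$, changes it by $o(1)$. So the determinant vanishes for any $M$ integer points near the image of the cube, and all these points lie on one hypersurface.
\end{proof}

\begin{definition}
A tuple $z\in\C^m$ is \emph{$\rho$-regular} if $\rho^{-1}\le|z_j|\le\rho$ and $|z_i-z_j|\ge\rho^{-1}$ for $i\ne j$. A set of $\rho$-regular tuples is \emph{$\rho$-spread} if any two of its members differ by at least $\rho^{-1}$ in every coordinate.
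\end{definition}

The next result says that an overdetermined system has few approximate solutions.

\begin{proposition}\label{count}
Let $V\subseteq\G^m$ be irreducible of dimension $m$, defined by polynomials $F_1,\dots,F_s$. Let $\mathcal P$ be a finite-dimensional normed space of polynomials of one multidegree, no non-zero element of which vanishes on $V$. For every $\varepsilon>0$ there is $N$ such that the following holds for all large $\rho$ and all $F_0\in\mathcal P$ of norm $1$. If $\mathcal Z$ is $\rho$-spread and
$$|F_i(z,g(z))|\le\rho^{-N}\qquad(z\in\mathcal Z,\ 0\le i\le s),$$
then $|\mathcal Z|\le\rho^\varepsilon$.
\end{proposition}

\begin{proof}
Let $\delta=\varepsilon/10m$, and cover the disc $|z|\le\rho^\delta$ by $O(\rho^{4\delta})$ discs of radius $\rho^{-\delta}$. Each coordinate of a member of $\mathcal Z$ is either \emph{small}, and lies in one of these discs, or \emph{large}, and has $x_j$ in one of the two quadrants of Remark \ref{hankel}. There are $O(\rho^{4m\delta})$ possible patterns. It is enough to bound by $\rho^{\varepsilon/2}$ the number of members with a given pattern, so we fix one.

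We introduce parameters as follows. For large $j$, they are $x_j$ and a real number $\kappa_j$ with $|\Re x_j-\pi\kappa_j|\le\pi$, and we put
$$Q_j=e^{\mp2\pi i\kappa_j}q(x_j),\qquad(a_j,b_j)=\big(g_1(x_j)+Q_jg_2(x_j),\,1+Q_j\big).$$
For small $j$, the parameter is $z_j$, and $\kappa_j=0$. We let $(a_j,b_j)$ be $(z_jf'(z_j),f(z_j))$, divided by the norm of this vector at the centre of the disc. To each member of $\mathcal Z$ we assign parameters with $\kappa\in\Z^m$. For these, $a_j/b_j=g(z_j)$.

By Remark \ref{hankel}, $|(a_j,b_j)|$ lies between two fixed powers of $\rho$. By Cauchy's estimates, each derivative of $a_j,b_j,Q_j,g_1,g_2$ is bounded by a power of $\rho$. Let $A_N$ be the set of parameters for which $z$ is $\rho$-regular and $|F_i(z,a,b)|\le\rho^{-N}$ for all $i$.

Replace $g_1,g_2,qe^{\mp2ix}$ by long partial sums of their expansions, and replace the pairs $(a_j,b_j)$ with $j$ small by Taylor polynomials. The only transcendental functions left are $e^{\pm2i(x_j-\pi\kappa_j)}$, whose exponents have bounded imaginary part. So for large $\rho$ there is a set $A$ with
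$$A_{N+1}\subseteq A\subseteq A_N$$
which belongs to a definable family. The family depends on $N$, but not on $\rho$, $F_0$ or the discs.

We prove the following by induction on $e$. The case $Y=\C^m$ gives the proposition.

\medskip
$(*_e)$ \emph{For all $D$ and $\varepsilon'>0$ there is $N$ such that, for large $\rho$ and any variety $Y\subseteq\C^m$ of dimension at most $e$ and degree at most $D$, at most $\rho^{\varepsilon'}$ members of $\mathcal Z$ have parameters in $A_{N+1}$ with $\kappa\in Y$.}
\medskip

We may assume that $Y$ is irreducible of dimension $e$, and that $\kappa'=(\kappa_1,\dots,\kappa_e)$ is algebraically independent on it. Parametrize $A\cap\{\kappa\in Y\}$ by $C^N$ maps $\varphi$ with derivatives $O(\rho)$. Put $\eta=\varepsilon'/12m$, and cut the domains into $O(\rho^{3m\eta})$ cubes of side $\rho^{-\eta}$. Call a cube \emph{crowded} if its image contains the parameters of two members of $\mathcal Z$.

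\begin{claim}\label{thin}
Fix $C_0$. If $N$ is large enough, then for large $\rho$ all $e\times e$ minors of the Jacobian of $\kappa'\circ\varphi$ are at most $\rho^{-C_0}$ on every crowded cube. For $e=0$, this means that no cube is crowded.
\end{claim}

\begin{proof}
Suppose not. We get a sequence of counterexamples with $N\to\infty$ and $\rho\to\infty$ as fast as we like, each with a marked point of a crowded cube where some minor exceeds $\rho^{-C_0}$. We may assume that the dimension of the cube, the set of large indices and their quadrants are fixed.

Take an ultraproduct. Let $k_0\supseteq\C$ be the field of complex sequences bounded by a power of $\rho$, modulo the \emph{negligible} ones, which are smaller than every power of $\rho$. Taking Taylor series at the marked points, we turn $z_j,\kappa_j,a_j,b_j$, and $Q_j,g_1(x_j),g_2(x_j)$ for large $j$, into formal power series over $k_0$. We keep the same names. All the differential equations above remain true for these series.

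The functions $F_i(z,a,b)\circ\varphi$ are negligible on the whole unit cube, and each of their derivatives is bounded by a power of $\rho$. By finite differences, all their derivatives are negligible. So the point with coordinates $z_j$ and $w_j=(a_j:b_j)$ lies on $V$ and on the hypersurface given by the residue of $F_0$, which does not contain $V$. Hence
\begin{equation}\label{small}
\td(k_0(z,w)/k_0)\le m-1.
\end{equation}
Any $e+1$ coordinates satisfy a non-zero polynomial of degree at most $D$ on $Y$. Normalizing these polynomials, we get $\td(k_0(\kappa)/k_0)\le e$. By the choice of the marked point, $d\kappa_1,\dots,d\kappa_e$ are independent.

The series $z_j$ are non-zero and distinct by regularity. They are also non-constant. Indeed, the derivatives of $z_j\circ\varphi$ of any fixed order are $O(\rho^2)$. If those of orders $1$ to $\lceil4/\eta\rceil$ were negligible at the marked point, then by Taylor's formula $z_j$ would vary by less than $\rho^{-1}$ on the cube. This is impossible on a crowded cube.

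Choose a combination $\partial$ of the partial derivatives, with coefficients in the fraction field, such that $\partial z_j\ne0$ for all $j$. If $e\ge2$, we require also that $\partial$ kills $e-1$ general $\C$-linear combinations of $\kappa_1,\dots,\kappa_e$. This is possible, since the span of their differentials contains none of the non-zero forms $dz_j$. Pass to the algebraic closure and let $k$ be the field of constants. Then $\td(k(\kappa)/k)\le1$.

Without adding constants, adjoin $E_j\ne0$ with $\partial E_j=\pm2\pi iE_j\partial\kappa_j$. Let $l$ be the rank over $\Q$ of the $\kappa_j$ modulo $k$. Then $\td(k(E)/k)\le l$. We now find three distinct solutions of the Riccati equation for each $z_j$.

If $j$ is small, or if $Q_j=0$, then $w_j$ is a solution. It is finite because $\partial z_j\neq0$. We adjoin two more solutions. Otherwise $z_j\partial(Q_jE_j)=(g_2-g_1)Q_jE_j\partial z_j\neq0$, and we take
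$$g_1,\qquad g_2,\qquad\frac{g_1+Q_jE_jg_2}{1+Q_jE_j}.$$
Here $Q_j$ is a rational function of $w_j,g_1,g_2$. So in both cases the three solutions add at most $2$ to the transcendence degree of $k(z,w,E)$. By (\ref{small}), the total transcendence degree over $k$ is at most $(m-1)+1+l+2m=3m+l$. This contradicts Lemma \ref{ax}.
\end{proof}

The cubes which are not crowded contribute $O(\rho^{\varepsilon'/4})$ members, and this proves $(*_0)$. Let $e\ge1$. Take $d,C_1$ from Lemma \ref{det} for $\varepsilon'/4$, and apply Claim \ref{thin} with $C_0=2eC_1$.

Let $B\subseteq\R^e$ be the image of a crowded cube under $\kappa'\circ\varphi$. By definable choice, $B$ is the image of a definable subset of the cube of dimension at most $e$. This subset has bounded $e$-dimensional volume, so $B$ has measure $O(\rho^{-C_0})$. Hence every point of $B$ is within $\rho^{-C_1}$ of the boundary of $B$, which has dimension less than $e$. By Lemma \ref{det}, the integer points of $B$ lie on $O(\rho^{\varepsilon'/4})$ hypersurfaces of degree at most $d$. Each of them cuts $Y$ in a variety of dimension less than $e$ and degree at most $Dd$. We apply $(*_{e-1})$ with exponent $\varepsilon'/4$ to these varieties, taking $N$ large enough for this too. The total is $O(\rho^{3\varepsilon'/4})$, which proves $(*_e)$.
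\end{proof}

\begin{remark}\label{tan}
For the tangent function, the overdetermined system $\tan x=\tan(x^2/\pi)=0$ has the solutions $x\in\pi\Z$. So Proposition \ref{count} is false for half-integral orders.
\end{remark}

\begin{definition}
A system is \emph{rich} if there is $\gamma>0$ such that, for all large $\rho$, it has at least $\rho^\gamma$ solutions whose tuples $z$ form a $\rho$-spread set.
\end{definition}

By Proposition \ref{count}, the solutions of a rich system are Zariski dense.

\begin{lemma}\label{newton}
Let $V$ be a system and $\gamma>0$. Suppose that for every $N$ and all large $\rho$, there are $\rho^\gamma$ points of $V$ whose tuples $z$ form a $\rho$-spread set and which satisfy $\dist(w_j,g(z_j))\le\rho^{-N}$ for all $j$. Then $V$ is rich.
\end{lemma}

\begin{proof}
By Corollary \ref{trans}, there is a polynomial $F$, non-zero on $V$, which vanishes wherever $V$ is singular or the $\theta_j$ are not a basis of its cotangent space. By Proposition \ref{count}, there is $N_1$ such that, for all large $N$, all but $\rho^{\gamma/2}$ of the given points $p$ satisfy $|F(p)|\ge\rho^{-N_1}$.

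Fix such a point. By the \L ojasiewicz inequality, there is $C$, independent of $N$, with the following properties. Near $p$, the variety $V$ is parametrized by a ball of radius $\rho^{-C}$ centred at $p$. The derivatives of order at most $2$ of the parametrization are bounded by $\rho^C$. The determinant of the $\theta_j$ at $p$ is at least $\rho^{-C}$.

By (\ref{ric}), the spherical derivative of $g$ near $z_j$ is $O(\rho)$. So, after increasing $C$, we may assume that the map with components $w_j-g(z_j)$, written in the charts $w$ or $1/w$, has derivatives of order at most $2$ bounded by $\rho^C$ on the ball. Its value at $p$ is $O(\rho^{-N})$. Its differential at $p$ differs from $(\theta_j/z_j)_j$ by $O(\rho^{C-N})$. For large $N$, the inverse function theorem gives a solution within $\rho^{-2}$ of $p$. The solutions so obtained form a $2\rho$-spread set.
\end{proof}

\begin{lemma}\label{tower}
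Let $V'\subseteq\G^{n+1}$ be a system such that $V=V'_{[n]}$ is a rich system and $z_{n+1}$ is algebraic over $\C(V)$. Then $V'$ is rich.
\end{lemma}

\begin{proof}
Let $P(y)$ be the minimal polynomial of $z_{n+1}$ over $\C(V)$, with denominators cleared. Over a Zariski open subset of $V$, the variety $V'$ is defined by $P(z_{n+1})=0$, and $w_{n+1}$ is arbitrary. By freeness, $P(0)$ and the $P(z_j)$, $j\le n$, are non-zero on $V$.

Start with a $\rho$-spread set of $\rho^\gamma$ solutions of $V$. By Proposition \ref{count}, we may discard $O(\rho^{\gamma/2})$ of them and assume that the others lie in the open subset. We may also assume that at these points $P(0)$, the $P(z_j)$ and the leading coefficient of $P$ are at least $\rho^{-N_1}$ in absolute value. Choose a root $z_{n+1}$ at each of them. We get solutions of $V'$ which are $\rho^C$-regular for some $C$.

For every $c\in\C$, the polynomial $P(c)$ is non-zero on $V$, because $z_{n+1}$ is not constant. These polynomials lie in a finite-dimensional space, and their norms modulo the ideal of $V$ are bounded below. So by Proposition \ref{count} there is $N_2$ such that, for every $c$, at most $\rho^{\gamma/2}$ of the chosen roots are within $\rho^{-N_2}$ of $c$. A greedy choice gives a $\rho^{C+N_2}$-spread set of at least $\rho^{\gamma/3}$ solutions.
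\end{proof}

\section{Finding solutions}

\subsection{A divisor at infinity}

In this subsection, $V\subseteq\G^n$ is a simple system with function field $L$. We first split the equations into two groups. The argument about cycles in the following proof is the usual optimality criterion for matroid intersection (\cite{Sch}, Chapter 41).

\begin{lemma}\label{split}
There are a partition $[n]=I\cup T$, a non-empty set $S\subseteq T$ and a transcendence basis $(\xi_i)$ of $L$, with the following properties.
\begin{enumerate}
\item $\xi_i\in\{z_i,w_i\}$ for all $i$, with $\xi_i=z_i$ for $i\in S$ and $\xi_i=w_i$ for $i\in T\setminus S$.
\item Let $B_0$ and $B$ be the algebraic closures in $L$ of $\C(\xi_I)$ and $B_0(z_S)$. Then $z_j\in B$ for all $j$, and $z_i\in B_0$ and $w_i\in B\cup\{\infty\}$ for $i\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
By rotundity and Rado's theorem on independent transversals, there is a transcendence basis with $\xi_i\in\{z_i,w_i\}$. Call $i$ a $z$-index or a $w$-index accordingly, and choose the basis with as many $z$-indices as possible. Let $\xi_i'$ be the other coordinate. Draw an edge $i\to j$, loops allowed, if $\partial\xi_j'/\partial\xi_i\ne0$. Exchanging $\xi_i$ and $\xi_i'$ for all $i$ in a set $U$ gives a transcendence basis if and only if the principal minor of this Jacobian matrix on $U$ is non-zero.

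Give weight $1$ to the $w$-indices and $-1$ to the $z$-indices. We claim that no directed cycle has positive weight. Otherwise take a shortest one, with vertex set $U$. By maximality the minor on $U$ vanishes, so some other permutation of $U$ also runs along edges. This permutation is a single cycle, since otherwise one of its cycles would be shorter and have positive weight. An edge of the second cycle which is not in the first, together with a part of the first, forms a shorter cycle. The remaining edges of the two cycles, counted with multiplicity, split into cycles, of which at most one passes through all of $U$. The total weight is twice that of $U$. So some shorter cycle has positive weight, a contradiction.

Now delete all edges from $z$-indices to $z$-indices. Let $T$ be a strongly connected component of the remaining graph with no edge leaving it. Let $S$ be the set of $z$-indices in $T$, and let $I=[n]\setminus T$. No edge inside $T$ goes from a $w$-index to a $w$-index, since a cycle through such an edge would have positive weight. So every edge starting in $T\setminus S$ ends in $S$, and no edge goes from $S$ to a $w$-index in $I$. This gives (2).

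If $S$ were empty, we would have $\dim V_I\le\td(B/\C)=|I|$. By simplicity $I$ would be empty, and so $B=\C$. This contradicts freeness.
\end{proof}

Let $r=|S|=\td(B/B_0)$. Let $\mathcal M$ be the matroid on $T$ whose bases are the sets $S'$ such that $w_{T\setminus S'}$ is a transcendence basis of $L$ over $B$. It is dual to the matroid of the forms $dw_j\in\Omega_{L/B}$. So it is represented by a matrix with $r$ rows over $L$, and by specialization by such a matrix $\Lambda$ over $\C$. The set $S$ is a basis of $\mathcal M$.

\begin{lemma}\label{val}
There are a discrete valuation $v$ on $B$, trivial on $B_0$, and a basis $S'$ of $\mathcal M$ such that, with $p_j=-v(z_j)$:
\begin{enumerate}
\item $p_j>0$ for $j\in S'$;
\item $S'$ maximizes $\sum_{j\in S'}p_j$ among the bases of $\mathcal M$;
\item the $z_j$, $j\in S'$, are algebraically independent over $B_0$, and $v$ is a monomial valuation on the field they generate.
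\end{enumerate}
\end{lemma}

\begin{proof}
Take indeterminates $\lambda_j$, $j\in T$, and put $c_k=\sum_j\Lambda_{kj}\lambda_jz_j$ for $1\le k\le r$. By the Cauchy--Binet formula, the Jacobian of the $c_k$ with respect to $z_S$ is a polynomial in $\lambda$ in which $\prod_{j\in S}\lambda_j$ has a non-zero coefficient. So $B(\lambda)$ is algebraic over $B_0(\lambda,c)$. Take new indeterminates $u_k$. We embed $B(\lambda)$, over $B_0(\lambda)$, into the field of Puiseux series in $t$ over the algebraic closure of $B_0(\lambda,u)$, so that $c_k\mapsto u_k/t$. Let $v$ be the order in $t$, and write $z_j=a_jt^{-p_j}+\cdots$ with $a_j\ne0$.

Order the columns by decreasing $p_j$, and bring $\Lambda$ into row echelon form. This replaces the $u_k$ by independent linear combinations of them. Let $h_k$ be the value of $p_j$ at the pivot of row $k$. The pivot columns form the greedy basis of $\mathcal M$, so the maximal weight of a basis is $\sum h_k$. Let $\Lambda'$ be obtained by keeping in row $k$ only the entries with $p_j=h_k$. It has rank $r$. If the submatrix of $\Lambda'$ on $S'$ is invertible, then $S'$ is a basis of $\mathcal M$ of maximal weight, since the submatrix of $\Lambda$ is block triangular with the same diagonal blocks.

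Comparing leading terms in $c_k=u_k/t$, we get $h_k\ge1$ and $\sum_j\Lambda'_{kj}\lambda_ja_j\in\{0,u_k\}$. Differentiating with respect to $\lambda_i$ gives
$$\sum_j\Lambda'_{kj}\lambda_j\frac{\partial a_j}{\partial\lambda_i}=-\Lambda'_{ki}a_i.$$
The matrix on the right has rank $r$. By the Cauchy--Binet formula, there is a set $S'$ on which $\Lambda'$ is invertible and for which the matrix $(\partial a_j/\partial\lambda_i)_{j\in S',i\in T}$ has rank $r$. So the leading coefficients $a_j$, $j\in S'$, are algebraically independent over $B_0$. This gives (1)--(3).
\end{proof}

From now on we write $S$ for $S'$, and we normalize $v$ so that $v(B^\times)=\Z$. Choose a basis $y,s_2,\dots,s_r$ of the group of monomials in the $-z_j$, $j\in S$, with $v(y)<0$ and $v(s_i)=0$. By (3), the residues of the $s_i$ are algebraically independent over $B_0$. So $v$ is the order along a prime divisor $D$ of a smooth variety $\mathcal B$ with function field $B$.

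Let $\mathcal X\subseteq(\mathcal B\setminus D)\times(\P^1)^T$ be the closure of the image of $V$. We shrink $\mathcal B$ around the generic point of $D$ so that the following hold.
\begin{itemize}
\item $D$ is smooth, $(s_2,\dots,s_r)$ is a submersion on $D$, and $(z_I,w_I)$ is a morphism $\mathcal B\to\G^I$.
\item The functions $z_j$ and $z_i-z_j$, and the forms $dz_j\wedge\bigwedge_{i\in I}\theta_i$, have no zeros or poles outside $D$. The forms are non-zero by Corollary \ref{trans}(2).
\item All fibres of $\mathcal X$ are irreducible of dimension $|T|-r$, and their coordinate projections have the same dimensions as those of the generic fibre.
\end{itemize}
The coordinates give a morphism $\mathcal X\to V$.

\begin{lemma}\label{germ}
Suppose that every system in $\G^I$ has Zariski dense solutions. Then $\mathcal B$ contains a complex submanifold $\mathcal L$ with coordinates $t,s_2,\dots,s_r$, which range over a neighbourhood of a point $(0,\sigma)$ with $\sigma$ real and positive, such that $\mathcal L\cap D=\{t=0\}$ and the following hold on $\mathcal L$.
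\begin{enumerate}
\item $w_i=g(z_i)$ for $i\in I$.
\item The $-z_j$, $j\in S$, are multiplicatively independent monomials in $t,s_2,\dots,s_r$.
\item Each $z_j$ and each $z_i-z_j$ is a power of $t$ times a holomorphic function without zeros, and each $z_j$ is non-constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\sigma$ general among the positive real tuples, and let $D_\sigma$ be a component of the fibre $\{s=\sigma\}$ in $D$. The function field of $D$ is algebraic over $B_0(s)$. So $\xi_I$ is a transcendence basis on $D_\sigma$, and the functions $z_i\in B_0$, $i\in I$, remain non-constant and distinct there. Thus $D_\sigma$ maps generically finitely onto a system in $\G^I$.

By the assumption and Corollary \ref{trans}(1), there is a point of $D_\sigma$ where $w_i=g(z_i)$ and $z_i\neq0$ for all $i\in I$, and where the $\theta_i$, $i\in I$, are a basis of the cotangent space of $D_\sigma$. If $I=\emptyset$, then $D_\sigma$ is a point and there is nothing to check. Near this point, the equations (1) define a manifold $\mathcal L$ of dimension $r$ transverse to $D_\sigma$. So $s_2,\dots,s_r$ and a local equation $t$ of $D$ are coordinates on $\mathcal L$. Multiplying $t$ by a unit, we arrange that $y=t^{v(y)}$, which gives (2). The tangent space of $\mathcal L$ is the common kernel of the $\theta_i$, $i\in I$. So (3) follows from the way $\mathcal B$ was shrunk.
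\end{proof}

\subsection{Simple systems}

\begin{proposition}\label{simple}
Suppose that for $m<n$ every system in $\G^m$ has Zariski dense solutions. Then every simple system $V\subseteq\G^n$ is rich.
\end{proposition}

\begin{proof}
We use the manifold $\mathcal L$ of Lemma \ref{germ}. Let $\tau$ be a large real number and put $t=t'/\tau$, with $(t',s)$ near $(1,\sigma)$. For $j\in S$, we can write
$$x_j=2(-z_j)^{1/2}=\tau^{p_j/2}u_j.$$
By Lemma \ref{germ}(2), the $u_j$ are holomorphic coordinates near $(1,\sigma)$. They do not depend on $\tau$, and they are real at real points.

Each $z_j$, $j\in[n]$, is non-constant on $\mathcal L$. Expanding it in powers of $t$, we find a constant $c_j$, an integer $m_j$ and a non-constant holomorphic function $Z_j(u)$ such that
$$\tau^{m_j}(z_j-c_j)=Z_j(u)+O(1/\tau).$$
Choose a real point and a real direction in $u$-space along which all the $Z_j$ have non-zero derivative. Put $\ell=\tau^{-1/4r}$. Along a short fixed segment in this direction, place polydiscs $\Delta$ of radius $\ell$ whose real centres are $K\ell$ apart. Their number is at least a constant times $1/\ell$. If the constant $K$ is large, their images under each $Z_j$ are at least $\ell$ apart. By Lemma \ref{germ}(3), one point from each polydisc gives a $\tau^C$-spread set of tuples $z$, for a fixed $C$.

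The equations with $i\in I$ hold exactly on $\mathcal L$. So by Lemma \ref{newton}, it is enough to prove the following.

\begin{claim}\label{approx}
Fix $N$. If $\tau$ is large, then over each $\Delta$ there is a point of $\mathcal X$ with $\dist(w_j,g(z_j))\le\tau^{-N}$ for all $j\in T$.
\end{claim}

Let $X$ be the part of $\mathcal X$ over $\Delta$. It is an analytic set of pure dimension $|T|$, proper over $\Delta$. Normalize $dd^c$ so that the form $\omega=dd^c\log(1+|w|^2)$ has mass $1$ on $\P^1$. On $X$, put
$$\alpha_j=(g\circ z_j)^*\omega=dd^c\psi(z_j),\qquad\beta_j=w_j^*\omega,\qquad\eta=\ell^{-2}dd^c\sum_{j\in S}|u_j|^2.$$

Let $\delta_j=\log\dist(w_j,g(z_j))^2\le0$. Where $\delta_j$ is finite, $dd^c\delta_j=-\alpha_j-\beta_j$. Let $h$ be a smooth convex function which is the identity to the right of $-2N\log\tau$ and is constant to the left of $-2N\log\tau-1$. Then $\varphi_j=h(\delta_j)$ is smooth and is $O(\log\tau)$. The form
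$$E_j=\alpha_j+\beta_j+dd^c\varphi_j=(1-h'(\delta_j))(\alpha_j+\beta_j)+h''(\delta_j)\,d\delta_j\wedge d^c\delta_j$$
is smooth, closed and positive. It vanishes where $\dist(w_j,g(z_j))>\tau^{-N}$. So it is enough to show that $\int_X\chi\bigwedge_{j\in T}E_j>0$ for some function $\chi$. We take $\chi$ to be a product of radial cut-off functions $\chi_j(u_j)\ge0$ of one fixed shape, supported in the concentric polydisc of radius $\ell/2$.

\emph{The main term.} The set $S$ is a basis of $\mathcal M$, so every fibre of $X$ maps onto $(\P^1)^{T\setminus S}$. Hence
$$\int_X\chi\bigwedge_{j\in T}(\alpha_j+\beta_j)\ \ge\ \int_X\chi\bigwedge_{j\in S}\alpha_j\wedge\bigwedge_{j\in T\setminus S}\beta_j\ \ge\ \prod_{j\in S}\int\chi_j\,dd^c\psi(z_j).$$
The centre of the $j$-th disc is real. So by (\ref{psi}) and integration by parts, the $j$-th factor is $c\,\ell\tau^{p_j/2}+O(\log\tau)$ with $c>0$. Put $P=\sum_{j\in S}p_j$. The main term is thus at least a positive constant times
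\begin{equation}\label{mainterm}
\ell^r\tau^{P/2}=\tau^{P/2-1/4}.
\end{equation}

\emph{The error.} We use the Chern--Levine--Nirenberg argument. Let $\Theta$ be a product of $|T|-1$ smooth closed positive $(1,1)$-forms, and let $\varphi$ be a smooth function on $X$. Let $\chi'$ be a cut-off function of fixed shape, supported in a concentric polydisc $\Delta'\subseteq\Delta$ of radius comparable to $\ell$. Since the fibres of $X$ are compact, Stokes' theorem gives
\begin{equation}\label{cln}
\Big|\int_X\chi'\,dd^c\varphi\wedge\Theta\Big|=\Big|\int_X\varphi\,dd^c\chi'\wedge\Theta\Big|\le C\sup|\varphi|\int_{X|\Delta'}\eta\wedge\Theta.
\end{equation}

Write the difference $\bigwedge E_j-\bigwedge(\alpha_j+\beta_j)$ as a telescoping sum, each term of which contains one factor $dd^c\varphi_j$. Apply (\ref{cln}) to this factor. Then apply it to the remaining factors $E_i=\alpha_i+\beta_i+dd^c\varphi_i$, one at a time, on an increasing sequence of polydiscs. Finally, apply it to each factor $\alpha_i$, using $\psi(z_i)=O(\tau^{p_i^+/2}\log\tau)$, where $p_i^+=\max(p_i,0)$. We find that the error is at most a constant times a sum of terms
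\begin{equation}\label{err}
(\log\tau)^{|T|}\prod_{i\in S_1}\tau^{p_i^+/2}\int_X\eta^{|T|-|T_1|}\wedge\bigwedge_{j\in T_1}\beta_j,
\end{equation}
where $S_1,T_1\subseteq T$ are disjoint and $S_1\cup T_1\ne T$.

The integral in (\ref{err}) is bounded independently of $\tau$. Indeed, up to a constant it is a sum of averages of the number of isolated points of $X$ at which some of the $u_j$ and all the $w_j$, $j\in T_1$, take prescribed values. These numbers are bounded, because $X$ varies in a definable family.

The integral vanishes unless $T\setminus T_1$ is independent in $\mathcal M$, since otherwise the image of $X$ in $\Delta\times(\P^1)^{T_1}$ has dimension less than $|T|$. So in every non-zero term, $S_1$ is independent and has fewer than $r$ elements. The set $\{i\in S_1:p_i>0\}$ can be completed to a basis by adding at least one element of $S$. By Lemma \ref{val}(1) and (2), we get $\sum_{i\in S_1}p_i^+\le P-1$.

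So the error is $O(\tau^{P/2-1/2}(\log\tau)^{|T|})$. For large $\tau$, this is smaller than the main term (\ref{mainterm}). This proves Claim \ref{approx} and the proposition.
\end{proof}

\subsection{General systems}

\begin{theorem}\label{ec}
Let $\nu\notin\frac12+\Z$, and let $V\subseteq(\C\times\P^1)^n$ be irreducible, free and rotund, of dimension $n$. Then the points of $V$ with $w_j=g(z_j)$ for all $j$ are Zariski dense in $V$.
\end{theorem}

\begin{proof}
We use induction on $n$. Let $I$ be a minimal non-empty set with $\dim V_I=|I|$. Then $V_I$ is a simple system, so it is rich by Proposition \ref{simple}. As long as some $z_j$ with $j\notin I$ is algebraic over $\C(V_I)$, we add $j$ to $I$. By rotundity the new $V_I$ is again a system, and by Lemma \ref{tower} it is again rich. So at the end, the solutions of $V_I$ are Zariski dense.

If $I=[n]$, we are done. Otherwise the $z_j$ with $j\notin I$ are transcendental over $\C(V_I)$. So the components of a general fibre of $V\to V_I$ are free. They have dimension $n-|I|$, and they are rotund because $\dim V_{I\cup I'}-\dim V_I\ge|I'|$ for $I'$ disjoint from $I$. We apply the induction hypothesis to the fibres over general solutions of $V_I$.
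\end{proof}

\section{Quasiminimality}

\subsection{The pregeometry}

We define the closure by derivations, as Kirby does for exponential fields in \cite{K1}. For $z\in\C$, let $\theta_z=\theta(z,g(z))\in\Omega_{\C/\Q(\nu)}$. Put $b\in\cl(A)$ if $db$ lies in the span of $dA$ and all the forms $\theta_z$. This is a pregeometry, since it comes from linear span in a vector space. Its closed sets are algebraically closed subfields. They contain the poles of $g$ and are closed under $g$.

\begin{lemma}\label{ccp}
The closure of a finite set $A$ is countable.
\end{lemma}

\begin{proof}
Let $0\ne b\in\cl(A)$. Choose distinct non-zero $z_1=b,z_2,\dots,z_m$ such that $db$ is in the span of $dA$ and the $\theta_{z_j}$. Let $W$ be the locus of $p=(z,g(z))$ over the algebraic closure of $\Q(\nu,A)$. There are only countably many possibilities for $W$.

The point $p$ is generic, so near $p$ the variety $W$ is smooth, the forms $\theta_j$ have constant rank on $W$, and $dz_1$ lies in their span. Near $p$, each $\theta_j$ is a unit times the differential of a first integral of (\ref{ric}), and the graph of $g$ is a level set of this integral. By the constant rank theorem, the points of $W$ with $w_j=g(z_j)$ for all $j$ form a manifold near $p$, on which $z_1$ is constant. By second countability, each $W$ gives only countably many values $b$.
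\end{proof}

Let $K$ be a countable closed set. For finite $X\subseteq\C\setminus K$, let $d(X)$ be the dimension of $X$ over $K$, and put
$$\delta(X)=\td\big(K(X,g(X))/K\big)-|X|.$$
We call $X$ \emph{strong} over $K$ if $\delta(X)=d(X)$.

\begin{lemma}\label{predim}
We have $\delta(X)\ge d(X)$. Moreover, $X$ is contained in a strong set $Y$ with $d(Y)=d(X)$.
\end{lemma}

\begin{proof}
Since $K$ is closed, some derivation of $\C$ kills $K$ and all the $\theta_z$, but no element of $X$. By Lemma \ref{ax}, the forms $\theta_x$, $x\in X$, are independent in $\Omega_{\C/K}$. So $\delta(X)$ is the dimension of the span of $dX$ and $dg(X)$ modulo these forms. This is at least $d(X)$.

Let $a\subseteq X$ be a basis of $X$ over $K$. For each $b\in X$, write $db$ in $\Omega_{\C/K}$ as a combination of $da$ and of forms $\theta_y$ with $y\notin K$. Let $Y$ consist of $X$ and all the $y$ that occur with a non-zero coefficient. Let $\partial$ be a derivation that kills $K$, $a$ and the $\theta_y$, $y\in Y$. Then $\partial$ kills $X$. By Lemma \ref{ax}, the forms $\theta_y$ with $y\in Y$ and $\partial y\ne0$ are independent over the constants of $\partial$. Our relations then show that there is no such $y$. So the span of $dY$ and $dg(Y)$ is generated by $da$ and the $\theta_y$, $y\in Y$. Hence $\delta(Y)\le|a|=d(X)\le d(Y)\le\delta(Y)$.
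\end{proof}

In particular, if $X$ is strong, then $\delta(Y)\ge\delta(X)$ for all finite $Y\supseteq X$ disjoint from $K$.

Let $K_0=\cl(\emptyset)$. Let $\sigma:K\to K'$ be a field isomorphism between countable closed sets which fixes $K_0$ and commutes with $g$. Let $\mathcal F_\sigma$ be the set of all bijections $x\mapsto x'$ from a strong set $X$ over $K$ to a strong set $X'$ over $K'$ such that $\sigma$ extends to an isomorphism $K(X,g(X))\to K'(X',g(X'))$ with $x\mapsto x'$ and $g(x)\mapsto g(x')$.

\begin{lemma}\label{bf}
The maps $K\cup X\to K'\cup X'$ given by $\sigma$ and the members of $\mathcal F_\sigma$ form a back-and-forth system for $\C_\nu$.
\end{lemma}

\begin{proof}
By symmetry, it is enough to extend a member $X\to X'$ to a given $b\notin K\cup X$. Let $F$ and $F'$ be the algebraic closures of $K(X,g(X))$ and $K'(X',g(X'))$. Extend the isomorphism to a map $F\to F'$, still called $\sigma$.

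If $b\notin\cl(K\cup X)$, choose $b'\notin\cl(K'\cup X')$. By Lemma \ref{predim}, $b$ and $g(b)$ are algebraically independent over $F$, and $X\cup\{b\}$ is strong. The same holds for $b'$, so $b\mapsto b'$ works.

Otherwise there is a strong set $Y\supseteq X\cup\{b\}$ with $\delta(Y)=\delta(X)$. We extend the map to $Y$ by induction on $n=|Y\setminus X|$. Suppose that some $y\in Y\setminus X$ lies in $F$. Since $X$ and $X'$ are strong, $g(y)$ is transcendental over $F$ and $g(\sigma y)$ is transcendental over $F'$. So we can add $y\mapsto\sigma y$ and continue.

We may thus assume that the elements $y_1,\dots,y_n$ of $Y\setminus X$ are transcendental over $F$. The locus $V$ of $(y,g(y))$ over $F$ is then free. It is rotund because $X$ is strong, and it has dimension $n$ because $\delta(Y)=\delta(X)$. So $\sigma V$ is a system.

Let $W$ be the locus of $(Y,g(Y))$ over $K$. For each non-empty $I\subseteq[n]$, the projection of $W$ to the coordinates $(y_i,g(y_i))_{i\in I}$ has dimension at least $|I|+1$, by Lemma \ref{predim}. So there is a dense open $W^\circ\subseteq W$, defined over $K$, on which all fibres of this projection have dimension at most $\dim W-|I|-1$, for every such $I$. We may also assume that the $z$-coordinates are distinct on $W^\circ$. The point $(Y,g(Y))$ lies in $W^\circ$. So by Theorem \ref{ec}, there is a solution $(y',g(y'))$ of $\sigma V$ which, together with $(X',g(X'))$, gives a point of $\sigma W^\circ$.

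Suppose that $I=\{i:y_i'\in K'\}$ is non-empty. Then this point lies in a fibre defined over $K'$, and so has transcendence degree at most $\dim W-|I|-1$ over $K'$. This gives $\delta(X'\cup\{y_i':i\notin I\})\le\delta(X')-1$, which is impossible. So the $y_i'$ are distinct and lie outside $K'\cup X'$. Since $X'$ is strong, $(y',g(y'))$ has transcendence degree at least $n$ over $F'$. It is therefore generic in $\sigma V$, and $X'\cup y'$ is strong. So $y\mapsto y'$ is the required extension.
\end{proof}

\subsection{The main theorem}

Let $\mathcal R$ be the language with one relation symbol for each $L_{\infty,\omega}$-type over $K_0$ of a finite tuple in $\C_\nu$. Every finite tuple lies in $K_0\cup X$ for some strong $X$. By Lemma \ref{bf}, the type of $X$ is determined by the locus of $(X,g(X))$ over $K_0$. So $\mathcal R$ is countable.

\begin{theorem}\label{main}
Let $\nu\in\C$ with $\nu\notin\frac12+\Z$. Then every subset of $\C$ definable with parameters in $(\C,+,\cdot,J_{\nu+1}/J_\nu)$ is countable or co-countable. Moreover, in the language $\mathcal R$ and with the closure $\cl$, this is a quasiminimal pregeometry structure.
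\end{theorem}

\begin{proof}
Let $K$ be the closure of the parameters, which is countable by Lemma \ref{ccp}. If $a,a'\notin K$, then $a\mapsto a'$ belongs to $\mathcal F_{\mathrm{id}}$, by Lemma \ref{predim}. By Lemma \ref{bf}, $a$ and $a'$ satisfy the same formulas over $K$. This proves the first statement.

We now check Definition \ref{qm}. The relation $a\in\cl(b)$ is witnessed by a finite tuple $z$, and the condition on the witness depends only on the locus of $(a,b,z,g(z))$ over $\Q(\nu)$. This gives (QM1). Lemma \ref{ccp} gives (QM3), and (QM2) follows because $\C$ is uncountable. If countable closed sets $H,H'$ have the same type, their enumerations give an isomorphism $\sigma:H\to H'$ as in Lemma \ref{bf}. Then (QM4) follows as in the first paragraph.

For empty $H$, (QM5) is the back-and-forth property of $L_{\infty,\omega}$-equivalence. Let $H$ be closed, and suppose $\mathrm{tp}(H,b)=\mathrm{tp}(H',b')$. By Lemma \ref{predim}, there is a set $X\subseteq\cl(H,b)$, strong over $H$, which contains the entries of $b$ outside $H$. Choose a finite $h\subseteq H$ so that the locus of $(X,g(X))$ over $H$ is defined over $h$, $X\subseteq\cl(h,b)$, and $b$ is independent from $H$ over $h$. By the case of empty $H$, there is $X'$ with $\mathrm{tp}(h,b,X)=\mathrm{tp}(\sigma h,b',X')$.

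By (QM1), $b'$ is independent from $H'$ over $\sigma h$. So $X'$ is disjoint from $H'$, and its dimension over $H'$ is $d(X)$. The point $(X',g(X'))$ lies on the image under $\sigma$ of the locus of $(X,g(X))$. Hence $d(X')\le\delta(X')\le\delta(X)=d(X')$. So this point is generic and $X'$ is strong. Thus $X\to X'$ belongs to $\mathcal F_\sigma$, and Lemma \ref{bf} extends it to any given $a$. This proves (QM5).
\end{proof}

\begin{remark}
By Theorem 2.3 in \cite{BHHKK}, the quasiminimal class determined by $\C_\nu$ has exactly one member of each dimension, up to isomorphism. It is therefore categorical in every uncountable cardinal, and $\C_\nu$ is its member of cardinality continuum.
\end{remark}

\end{document}
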